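\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[equation]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mean}{mean}

\begin{document}

\title{Sharp exponents in the Dahlberg--Jerison--Kenig theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal $A_\infty$ exponents for the elliptic measure of symmetric operators whose coefficients do not depend on the transversal variable. If $\kappa<1$ bounds the normalized off-diagonal block of the coefficient matrix, then, at every scale, $|E|^{1/(1-\kappa)}\lesssim\omega(E)\lesssim|E|^{1/(1+\kappa)}$. Neither exponent can be improved when the boundary has dimension at least two. For periodic coefficients the estimate has explicit constants that depend on $\kappa$ alone.

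In particular, the $L^p$ Dirichlet problem for the Laplacian above a Lipschitz graph of slope at most $\tan\theta$ is solvable for $p>1+\sin\theta$ in every dimension. We also show that the planar range $p>1+2\theta/\pi$ fails in $\R^3$.
\end{abstract}
\maketitle

\section{Introduction}

\noindent This article is about the size of $\eps$ in Dahlberg's theorem \cite{D77}. The theorem says that the Poisson kernel of a Lipschitz domain satisfies a reverse H\"older inequality with exponent $2+\eps$, so that the Dirichlet problem is solvable in $L^p$ for some $p<2$. Jerison and Kenig \cite{JK} extended it to symmetric operators whose coefficients are independent of a transversal variable. The exponent $2$ comes from the Rellich identity. The gain $\eps$ comes from Gehring's lemma, and it depends on the dimension and the ellipticity in an unspecified way.

Quantitative information has been available mainly for small constants. Dindo\v{s}, Petermichl and Pipher \cite{DPP} obtained solvability for any given $p>1$ when the Lipschitz constant and a Carleson norm of the coefficients are small enough. Bortz, Egert and Saari \cite{BES}, building on \cite{FKP,BTZ}, bounded the logarithm of the $A_\infty$ constant of elliptic measure by a power of that Carleson norm, provided it is small. David, Li and Mayboroda \cite{DLM} carried the small constant theory over to rough boundaries. For a given Lipschitz constant, we know of an explicit range of exponents only in the plane, where conformal maps are available \cite{K80}.

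Our main result gives an explicit range in every dimension, with no smallness assumption, and the range is optimal. Write points of $\R^{n+1}_+$ as $(x,t)$ and consider
\begin{equation}\label{block}
L=-\dv A(x)\nabla,\qquad A=\begin{pmatrix}A_\parallel&b\\ b^T&c\end{pmatrix},
\end{equation}
where $A$ is real, symmetric, measurable and uniformly elliptic, and $c$ is scalar. We call
\[
\operatorname*{ess\,sup}_{x}\ \big(A_\parallel^{-1}b\cdot b\,/\,c\big)^{1/2}
\]
the \emph{tilt} of $A$. It is always less than $1$. The Laplacian above the graph of a function with Lipschitz constant $\tan\theta$ becomes, after flattening, an operator of tilt $\sin\theta$. The remaining terminology is in Section~\ref{sec:not}.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $0<\kappa<1$. Let $A$ be $\Lambda$-elliptic with tilt at most $\kappa$, and let $\omega$ be the elliptic measure of $L$ with pole at infinity. There is $C=C(n,\Lambda)$ such that for all balls $\Delta\subset\R^n$ and all Borel sets $E\subset\Delta$,
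\begin{equation}\label{eq:main}
\frac1C\Big(\frac{|E|}{|\Delta|}\Big)^{\frac1{1-\kappa}}\le\frac{\omega(E)}{\omega(\Delta)}\le C\Big(\frac{|E|}{|\Delta|}\Big)^{\frac1{1+\kappa}}.
\end{equation}
Consequently $\omega\in RH_q$ for $q<1+1/\kappa$ and $\omega\in A_r$ for $r>1/(1-\kappa)$. The $L^p$ Dirichlet problem for $L$ is solvable for all $p>1+\kappa$.

If $n\ge2$, then for no $\kappa$ can either exponent in \eqref{eq:main}, or any of these three ranges, be improved for all such $A$.
\end{theorem}

\begin{remarks}
(1) The exponents depend neither on $n$ nor on $\Lambda$. If the ratio of the extreme eigenvalues of $A(x)$ is at most $K$, then Wielandt's inequality allows $\kappa=(K-1)/(K+1)$. This gives solvability for $p>2K/(K+1)$ in every dimension.

(2) Estimate \eqref{eq:main} has the form of Astala's area distortion theorem \cite{A}. As there, the endpoint holds in weak form: $d\omega/dx$ is locally in $L^{1+1/\kappa,\infty}$.
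\end{remarks}

We deduce Theorem~\ref{thm:main} from a periodic inequality in which the dimension and the ellipticity do not appear at all.

\begin{theorem}\label{thm:per}
Let $A$ be $\mathbb Z^n$-periodic with tilt at most $\kappa\in(0,1)$. Regard $\omega$ as a probability measure on $\T^n$, and let $m$ be the probability measure proportional to $c(x)\,dx$. Then for all Borel sets $E\subset\T^n$,
\[
(1-\kappa)\,\omega(E)^{1+\kappa}\le m(E)\le\frac{\omega(E)^{1-\kappa}}{1-\kappa}.
\]
\end{theorem}

Our second topic is the Laplacian itself. For $0<\theta<\pi/2$, let $p_n(\theta)$ be the infimum of those $p$ for which the $L^p$ Dirichlet problem for the Laplacian is solvable above the graph of every $\varphi:\R^n\to\R$ with $|\nabla\varphi|\le\tan\theta$. In the plane, conformal mapping and Zygmund's exponential estimate for conjugate functions show that the wedge is the worst domain, so $p_1(\theta)=1+2\theta/\pi$. One might expect the wedge to be extremal in every dimension. It is not.

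\begin{theorem}\label{thm:lap}
For all $n\ge2$ and $0<\theta<\pi/2$,
\[
1+\frac{2\theta}{\pi}<p_n(\theta)\le1+\sin\theta.
\]
\end{theorem}

Thus $p_n(\theta)-1$ is determined up to a factor $\pi/2$, uniformly in $n$ and $\theta$. We do not find its exact value.

The main step in the proof of Theorem~\ref{thm:per} is Lemma~\ref{lem:key}, a Rellich inequality restricted to the level sets of an explicit function of the boundary gradient. We obtain it by truncating the conormal derivative through an obstacle problem. Integrating over the levels against $\lambda^{\pm\kappa-2}\,d\lambda$ then produces a perfect square, and the two signs give the two inequalities.

The truncation is adapted from Ouyang, Spector and Stockdale \cite{OSS}. They used an obstacle problem for the fractional Laplacian to prove a dimension-free weak type $(1,1)$ bound for the Riesz transform; see \cite{CJLL} for manifolds and Dirichlet spaces. Integration over levels is a familiar device in the theory of Burkholder's martingale inequalities \cite{Os}. For Rellich identities on periodic graphs see \cite{AA}. The examples for Theorem~\ref{thm:main} use a theorem of Romney and Vellis \cite{RV} on the Grushin plane. The lower bound in Theorem~\ref{thm:lap} rests on Wolff's discovery \cite{W} of a cubic term that vanishes in the plane but not in $\R^3$, and on his idea of iterating it.

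\section{Notation}\label{sec:not}

\noindent We write $\Delta(x,r)$ for a ball in $\R^n$, $T(\Delta(x,r))=\Delta(x,r)\times(0,r)$ for its Carleson box, and $e$ for the unit vector in the $t$ direction. The torus is $\T^n=\R^n/\mathbb Z^n$.

\begin{definition}[Elliptic matrices]
A symmetric matrix function $A$ is $\Lambda$-elliptic if $\Lambda^{-1}|\xi|^2\le A\xi\cdot\xi\le\Lambda|\xi|^2$ almost everywhere.
\end{definition}

The tilt of $A$ is at most $\kappa$ exactly when
$\left(\begin{smallmatrix}\kappa A_\parallel&b\\ b^T&\kappa c\end{smallmatrix}\right)$
is positive semidefinite almost everywhere. This condition is convex in $A$, so mollification preserves it. A $\Lambda$-elliptic matrix has tilt at most some $\kappa(\Lambda)<1$.

The shear $(x,t)\mapsto(x,t-\varphi(x))$ turns the operator $\dv_x(A_\parallel\nabla_x)+c_0(x)\partial_t^2$ above the graph of $\varphi$ into an operator \eqref{block} with
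\begin{equation}\label{shear}
b=-A_\parallel\nabla\varphi,\qquad c=c_0+A_\parallel\nabla\varphi\cdot\nabla\varphi.
\end{equation}
Its tilt is $\sin\theta$, where $\tan^2\theta$ is the essential supremum of $A_\parallel\nabla\varphi\cdot\nabla\varphi/c_0$. We always project measures on a graph to $\R^n$.

\begin{definition}[Elliptic measure]
Let $G$ be a positive solution of $LG=0$ that vanishes continuously on an open part of the boundary. Its \emph{Riesz measure} $\omega_G$ is defined there by
\[
\int F(x,0)\,d\omega_G=-\iint A\nabla G\cdot\nabla F\,dx\,dt
\]
for test functions $F$. Up to a constant factor there is one positive solution in $\R^{n+1}_+$ that vanishes on the whole boundary. Its Riesz measure is the \emph{elliptic measure with pole at infinity}.
\end{definition}

We use the following consequence of the estimates of Caffarelli, Fabes, Mortola and Salsa \cite{CFMS}; see also \cite[Chapter~1]{K94}.

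\begin{lemma}\label{lem:cfms}
Let $G_1,G_2$ be positive solutions of the same $\Lambda$-elliptic equation in $T(4\Delta)$ that vanish continuously on $4\Delta$. Then
\[
\frac{\omega_{G_1}(E)}{\omega_{G_1}(\Delta)}\approx\frac{\omega_{G_2}(E)}{\omega_{G_2}(\Delta)}\qquad\text{for all Borel sets }E\subset\Delta.
\]
Moreover, elliptic measure with pole at infinity is doubling. All constants depend only on $n$ and $\Lambda$.
\end{lemma}

\begin{definition}[Weights]
Let $d\omega=w\,dx$, and denote averages over $\Delta$ by $(\cdot)_\Delta$. We write $\omega\in RH_q$ if $(w^q)_\Delta\le C(w_\Delta)^q$ for all balls. We write $\omega\in A_r$ if $w_\Delta\,\big((w^{-1/(r-1)})_\Delta\big)^{r-1}\le C$ for all balls.
\end{definition}

The $L^p$ Dirichlet problem is called solvable if the nontangential maximal function of the solution is bounded in $L^p$ by the boundary datum. This is equivalent to $\omega\in RH_{p'}$, where $1/p+1/p'=1$; see \cite{K94}.

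\section{Quantitative estimates for periodic coefficients}

\noindent In this section $A$ is periodic with tilt at most $\kappa\in(0,1)$, and we work on $\T^n\times(0,\infty)$. Multiplying $A$ by a constant, we assume $dm=c\,dx$. Integrals without a domain are over $\T^n$.

For $f\in C^\infty(\T^n)$ let $u_f$ be the bounded solution with boundary values $f$. By Harnack's inequality, $u_f$ tends to a constant exponentially fast as $t\to\infty$, at a rate depending only on $n$ and $\Lambda$. Let $\chi$ be a periodic solution of
\begin{equation}\label{corr}
\dv_x(A_\parallel\nabla\chi+b)=0.
\end{equation}
Then $t+\chi(x)$ solves $Lu=0$, and subtracting the bounded solution with datum $\chi$ gives the positive solution vanishing on the boundary. Green's identity for this solution and $u_f$ shows that
\begin{equation}\label{limit}
\int f\,d\omega=\lim_{t\to\infty}u_f(x,t).
\end{equation}

Until the last step of the proof of Theorem~\ref{thm:per} we assume that $A$ is smooth. Then $u_f$ is smooth up to the boundary, and its derivatives decay exponentially.

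\subsection{A localized Rellich inequality}

A \emph{solution of slope $a\in\R$} is a function $U=a(t+\chi)+u_f$ with $f\in C^\infty(\T^n)$. We record its boundary gradient and the coefficient $b$ in normalized form:
\[
z=\partial_tU|_{t=0},\qquad y=c^{-1/2}A_\parallel^{1/2}\nabla_xU|_{t=0},\qquad\beta=c^{-1/2}A_\parallel^{-1/2}b.
\]
Then $|\beta|\le\kappa$, and on the boundary
\[
e\cdot A\nabla U=c\,(z+\beta\cdot y),\qquad A\nabla U\cdot\nabla U=c\,(|y|^2+2z\,\beta\cdot y+z^2).
\]

\begin{lemma}\label{lem:rellich}
There is $\tau\in[1-\kappa^2,1]$, depending only on $A$, such that every solution of slope $a$ satisfies
\begin{equation}\label{cons}
\int(z+\beta\cdot y)\,dm=\tau a,\qquad\int(z^2-|y|^2)\,dm=\tau a^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $A$ is symmetric and independent of $t$, the vector fields
\[
A\nabla U\qquad\text{and}\qquad 2\,\partial_tU\,A\nabla U-(A\nabla U\cdot\nabla U)\,e
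\]
are divergence free. The integrals in \eqref{cons} are their fluxes through $\{t=0\}$. Letting $t\to\infty$, we may therefore compute them for $a(t+\chi)$.

For this solution $z=a$ and $y=ay_\chi$, where $y_\chi=c^{-1/2}A_\parallel^{1/2}\nabla\chi$. Testing \eqref{corr} with $\chi$ gives $\int\beta\cdot y_\chi\,dm=-\int|y_\chi|^2\,dm$. Hence $\int|y_\chi|^2\,dm\le\kappa^2$, and \eqref{cons} holds with $\tau=1-\int|y_\chi|^2\,dm$.
\end{proof}

Let $(y_f,z_f)$ be the boundary gradient of $u_f$. The Dirichlet-to-Neumann operator is
\[
\cN f=-(z_f+\beta\cdot y_f),\qquad\text{with form}\qquad\cE(f,g)=\int g\,\cN f\,dm=\iint A\nabla u_f\cdot\nabla u_g.
\]
As $A$ is smooth, $\cN$ is an elliptic pseudodifferential operator of order one. It is self-adjoint on $L^2(m)$ with domain $H^1(\T^n)$ and form domain $H^{1/2}(\T^n)$, and its kernel consists of the constants. Since $\cE(f,f)$ is the least energy of an extension of $f$, truncations do not increase it. So $\cE$ is a Dirichlet form and $e^{-s\cN}$ preserves positivity.

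The map $f\mapsto(y_f,z_f)$ extends continuously from $H^1$ to $L^2$. Thus \eqref{cons} remains true if $(y,z)$ is replaced by $(y+y_f,z+z_f)$ with $f\in H^1$.

The next lemma is a Lewy--Stampacchia estimate for the Signorini problem. It plays the role of the decomposition in \cite{OSS}.

\begin{lemma}\label{lem:obst}
Let $h\in C^\infty(\T^n)$ with $\int h\,dm<0$. There is a nonnegative $f\in H^1(\T^n)$ such that, almost everywhere,
\[
\cN f=h\ \text{ on }\{f>0\},\qquad h\le\cN f\le0\ \text{ on }\{f=0\}.
\]
\end{lemma}

\begin{proof}
Write $h=h_+-h_-$. If $h_+\equiv0$, take $f=0$. Otherwise consider on $H^{1/2}$ the convex continuous functional
\[
J(f)=\tfrac12\cE(f,f)-\int h_+f\,dm+\int h_-f_+\,dm.
\]
On constants $s$ we have $J(s)\ge\gamma|s|$ with $\gamma=\min\{\int h_+\,dm,-\int h\,dm\}>0$. Together with Poincar\'e's inequality this shows that $J$ is coercive. Since $J(f_+)\le J(f)$, there is a nonnegative minimizer $f$.

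The Euler--Lagrange equation reads $\cN f=h_+-\vartheta h_-$, where $0\le\vartheta\le1$ and $\vartheta=1$ on $\{f>0\}$. Hence $\cN f\in L^2$, so $f\in H^1$. Also $\cN f\ge h$, with equality on $\{f>0\}$. Finally, $\cN f$ is the $L^2$ limit of $(f-e^{-s\cN}f)/s$ as $s\downarrow0$, and these functions are nonpositive on $\{f=0\}$.
\end{proof}

For a solution $U$ and $\lambda\in\R$ put
\begin{equation}\label{Psi}
\begin{split}
\Psi_\lambda&=|y+\lambda\beta|^2-(z-\lambda)^2\\
&=(|y|^2-z^2)+2\lambda(z+\beta\cdot y)-\lambda^2(1-|\beta|^2).
\end{split}
\end{equation}
Since $|\beta|<1$, the function $\lambda\mapsto\lambda-z-|y+\lambda\beta|$ increases strictly from $-\infty$ to $\infty$. Let $\mu=\mu(x)$ be its zero. Then $\mu\ge z$, and
\begin{equation}\label{sign}
\Psi_\lambda\le0\ \text{ where }\mu\le\lambda,\qquad\Psi_\lambda>0\ \text{ where }z\le\lambda<\mu.
\end{equation}

\begin{lemma}\label{lem:key}
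If $U$ has slope $a\ge0$ and $\lambda\ge a$, then
\[
\int_{\{\mu>\lambda\}}(z-\lambda)^2\,dm\le\int_{\{\mu>\lambda\}}|y+\lambda\beta|^2\,dm.
\]
\end{lemma}

\begin{proof}
We have to show that
\begin{equation}\label{goal}
\int\Psi_\lambda\,dm\ge\int_{\{\mu\le\lambda\}}\Psi_\lambda\,dm.
\end{equation}
Put
\[
h=(z-\lambda)+\beta\cdot(y+\lambda\beta)=z+\beta\cdot y-\lambda(1-|\beta|^2).
\]
By \eqref{cons} and \eqref{Psi},
\[
\int\Psi_\lambda\,dm=\tau a(\lambda-a)+\lambda\int h\,dm.
\]
If $\int h\,dm\ge0$, this is nonnegative, and \eqref{goal} follows from \eqref{sign}.

Otherwise take $f$ from Lemma~\ref{lem:obst}. Let $y'=y+y_f$ and $z'=z+z_f$, and define $\Psi'_\lambda$ and $h'$ from $(y',z')$ by the same formulas. Then $h'=h-\cN f$, so $h'\le0$ almost everywhere and $h'=0$ on $\{f>0\}$. On $\{f=0\}$ we have $\nabla f=0$ almost everywhere, and therefore
\[
y'=y,\qquad z'=z-\cN f\ge z.
\]

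We claim that $\Psi'_\lambda\ge\Psi_\lambda1_{\{\mu\le\lambda\}}$ almost everywhere. Suppose first that $f>0$ or $z'\ge\lambda$. In the first case $h'=0$, and in the second $0\le z'-\lambda\le-\beta\cdot(y'+\lambda\beta)$. Either way,
\[
|z'-\lambda|\le|\beta\cdot(y'+\lambda\beta)|\le|y'+\lambda\beta|.
\]
So $\Psi'_\lambda\ge0$, and the claim follows from the first part of \eqref{sign}. At the remaining points $y'=y$ and $z\le z'<\lambda$. There $\Psi'_\lambda\ge\Psi_\lambda$, and the claim follows from the second part of \eqref{sign}.

The identities \eqref{cons} hold for $(y',z')$ with the same $a$. By \eqref{Psi}, $\int\Psi'_\lambda\,dm=\int\Psi_\lambda\,dm$. Integrating the claim gives \eqref{goal}.
\end{proof}

\subsection{Integration over the levels}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
Let $z\in C^\infty(\T^n)$ with $0\le z\le1$ and $z\not\equiv0$, and put $a=\int z\,d\omega\in(0,1]$. We prove
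\begin{equation}\label{smooth}
(1-\kappa)\,a^{1+\kappa}\le\int z\,dm\le\frac{a^{1-\kappa}}{1-\kappa}.
\end{equation}
By \eqref{limit} and the $t$-independence of $A$,
\[
U(x,t)=a(t+\chi(x))-\int_t^\infty(u_z(x,t')-a)\,dt'
\]
is a solution of slope $a$. It satisfies $\partial_tU=u_z$, so our two uses of the letter $z$ agree. Let $y$ and $\mu$ belong to $U$, and put
\[
\nu=\min\{1,\max\{a,\mu\}\}.
\]
Then $z\le\nu$ and $a\le\nu\le1$, and $\{\nu>\lambda\}=\{\mu>\lambda\}$ for $a<\lambda<1$.

Fix $s\in\{\kappa,-\kappa\}$ and define, at each point of $\T^n$,
\[
P(\lambda)=\frac{z^2-|y|^2}{1-s}\,\lambda^{s-1}+\frac{2(z+\beta\cdot y)}{s}\,\lambda^{s}-(1-s)\,\lambda^{s+1}.
\]
Since $(1-s)(1+s)=1-\kappa^2\le1-|\beta|^2$, we have $P'(\lambda)\ge\lambda^{s-2}\Psi_\lambda$. Fubini's theorem and Lemma~\ref{lem:key} give
\begin{equation}\label{PP}
\int\big(P(\nu)-P(a)\big)\,dm\ge\int_a^1\lambda^{s-2}\int_{\{\mu>\lambda\}}\Psi_\lambda\,dm\,d\lambda\ge0.
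\end{equation}

Let
\[
C_s=\frac1{1-s}+\frac2s=\frac{2-s}{s(1-s)},
\]
which has the sign of $s$. By \eqref{cons},
\[
\int P(a)\,dm=\big(\tau C_s-(1-s)\big)\,a^{1+s}.
\]
To bound $P(\nu)$ we use $|\beta\cdot y|\le|s|\,|y|$ and complete the square:
\[
P(\nu)\le z\nu^s\Big(\frac{z/\nu}{1-s}+\frac2s\Big)-\frac{\nu^{s-1}}{1-s}\big(|y|-(1-s)\nu\big)^2\le C_s\,\nu^sz\le C_s\,z.
\]
The last step holds for both signs of $s$, because $\nu\le1$. Inserting these two facts in \eqref{PP}, we obtain
\[
\big(\tau C_s-(1-s)\big)\,a^{1+s}\le C_s\int z\,dm.
\]
For $s=\kappa$ we use $\tau\ge1-\kappa^2$ and get
\[
\int z\,dm\ge(1-\kappa)\Big(1+\kappa-\frac{\kappa(1-\kappa)}{2-\kappa}\Big)a^{1+\kappa}\ge(1-\kappa)\,a^{1+\kappa}.
\]
For $s=-\kappa$ we divide by $C_s<0$, use $\tau\le1$, and get
\[
\int z\,dm\le\Big(1+\frac{\kappa(1+\kappa)^2}{2+\kappa}\Big)a^{1-\kappa}\le\frac{a^{1-\kappa}}{1-\kappa}.
\]
This proves \eqref{smooth} for smooth $A$.

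For measurable $A$, take mollifications $A_j\to A$ almost everywhere. They obey the same bounds on ellipticity and tilt, and the measures $m_j$ converge to $m$. For fixed smooth $z$, the solutions with datum $z$ converge in energy, hence locally uniformly. They approach their limits at $t=\infty$ at a uniform rate, so $\int z\,d\omega_j\to\int z\,d\omega$ by \eqref{limit}. Thus \eqref{smooth} holds for $A$. Finally, approximate $1_E$ in $L^1(m+\omega)$ by smooth functions with values in $[0,1]$.
\end{proof}

For small tilt, the theorem controls the quantity in the $A_\infty$ constant of \cite{BES}, taken over the torus, with an absolute constant.

\begin{corollary}
If $\kappa\le1/2$ in Theorem~\ref{thm:per}, then $w=d\omega/dm$ satisfies
\[
\log\int w\,dm-\int\log w\,dm\le20\kappa^2.
\]
\end{corollary}

\begin{proof}
Apply the theorem to $\{w>e^\lambda\}$ and $\{w<e^{-\lambda}\}$, where $\lambda>0$. Since $(1-\kappa)^{-1/\kappa}\le4$, these sets have $m$-measure at most $4e^{-\lambda(1/\kappa+1)}$ and $4e^{-\lambda(1/\kappa-1)}$, respectively. The quantity to be estimated equals $\int(w-1-\log w)\,dm$. By the layer cake formula it is at most $4\int_0^\infty\lambda\,(e^{-\lambda/\kappa}+e^{-\lambda/(2\kappa)})\,d\lambda=20\kappa^2$.
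\end{proof}

\section{An application to the half-space and to Carleson perturbations}

\begin{proof}[Proof of the estimates in Theorem~\ref{thm:main}]
Decreasing $\kappa$ strengthens \eqref{eq:main}, so we may assume $\kappa\le\kappa(\Lambda)$. By translation and dilation we may also assume $\Delta=\Delta(0,1/10)$.

Let $\tilde A$ be the periodic extension of the restriction of $A$ to $[-\frac12,\frac12)^n$. Let $\tilde\omega$ be its elliptic measure with pole at infinity, normalized to have mass one on a period cell. The two operators agree in $T(4\Delta)$, and $\tilde\omega(\Delta)\approx1$ by doubling. Lemma~\ref{lem:cfms} therefore gives
\[
\omega(E)/\omega(\Delta)\approx\tilde\omega(E),\qquad E\subset\Delta.
\]
Since $m(E)\approx|E|/|\Delta|$, Theorem~\ref{thm:per} yields \eqref{eq:main}.

In particular $d\omega=w\,dx$. Applying \eqref{eq:main} to level sets of $w$, we find for $\lambda>1$ that
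\[
\frac{|\{x\in\Delta:w>\lambda w_\Delta\}|}{|\Delta|}\le\Big(\frac C\lambda\Big)^{\frac1\kappa+1},\qquad
\frac{|\{x\in\Delta:w<w_\Delta/\lambda\}|}{|\Delta|}\le\Big(\frac C\lambda\Big)^{\frac1\kappa-1}.
\]
The first bound gives $RH_q$ for $q<1+1/\kappa$, and hence $L^p$ solvability for $p>1+\kappa$. The second gives $A_r$ whenever $1/(r-1)<1/\kappa-1$, that is, for $r>1/(1-\kappa)$.
\end{proof}

In view of \eqref{shear}, this also proves the upper bound in Theorem~\ref{thm:lap}.

The range persists for coefficients that depend on $t$ through a small Carleson perturbation. Indeed, for symmetric elliptic operators a given class $RH_q$ is preserved when the Carleson norm below is small enough, in terms of $n$, $\Lambda$, $q$ and the $RH_q$ constant of the unperturbed operator. This goes back to Dahlberg \cite{D86}; the form we use is \cite[Theorem~1.1]{CHM}. Combining it with Theorem~\ref{thm:main} gives the following.

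\begin{corollary}\label{cor:carl}
Let $A$ be as in Theorem~\ref{thm:main} and let $p>1+\kappa$. There is $\eps=\eps(n,\Lambda,\kappa,p)>0$ such that the $L^p$ Dirichlet problem is solvable for $-\dv B\nabla$ whenever $B(x,t)$ is symmetric, $\Lambda$-elliptic and
\[
\sup_\Delta\frac1{|\Delta|}\iint_{T(\Delta)}\ \sup_{|Y-(x,t)|<t/2}|B(Y)-A(Y)|^2\,\frac{dx\,dt}t\le\eps.
\]
\end{corollary}

\section{Lower bounds}

\noindent We work with $n=2$. Adding variables on which nothing depends gives examples for all $n\ge2$. Throughout, $0<\theta<\pi/2$ and $M=\tan\theta$.

\subsection{Measurable coefficients}

The next lemma shows that both exponents in \eqref{eq:main} are optimal. It also shows that the three ranges are optimal, because by H\"older's inequality $RH_q$ implies the upper bound in \eqref{eq:main} with exponent $1/q'$, and $A_r$ implies the lower bound with exponent $r$. This completes the proof of Theorem~\ref{thm:main}.

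\begin{lemma}
Let $\kappa=\sin\theta$ and $\eps>0$, and fix a sign $\pm$. There are an elliptic matrix $A$ of tilt $\kappa$ and sets $E_j$ in a fixed ball such that $0<|E_j|\to0$ and
\[
\omega(E_j)\approx|E_j|^{\alpha},\qquad\text{where}\quad\Big|\alpha-\frac1{1\pm\kappa}\Big|<\eps.
\]
\end{lemma}

\begin{proof}
For $0<\delta<1$ let $\mathbb G$ be the Grushin plane, that is, $\R^2$ with the length metric of
\[
dr^2+|r|^{2(\delta-1)}\,dv^2.
\]
Romney and Vellis \cite{RV} proved that there is a bi-Lipschitz homeomorphism $\Phi$ from the Euclidean plane onto $\mathbb G$. (Their parameter is $1-\delta\in(0,1)$.) The line $\{r=0\}$ has Hausdorff dimension $2-\delta$ in $\mathbb G$, so its preimage is a null set. Off that line, $\mathbb G$ is Riemannian with area element $|r|^{\delta-1}\,dr\,dv$.

The pullback of the metric by $\Phi$ is a measurable metric $g$ on $\R^2$, uniformly comparable to the Euclidean one. The function $\rho=|r|\circ\Phi$ is Lipschitz, and $|\nabla\rho|_g=1$ almost everywhere. Consider
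\[
\dv_x\big(\sqrt{\det g}\;g^{-1}\nabla_x\big)+\sqrt{\det g}\;\partial_t^2\qquad\text{in}\qquad\{t>\mp M\rho(x)\}.
\]
By \eqref{shear}, flattening produces a uniformly elliptic matrix $A$ of tilt $\kappa$.

A function of $(|r|,t)$ solves this equation if it is a weak solution of $\dv(|r|^{\delta-1}\nabla G)=0$ in the $(r,t)$ plane. To see this, write the weak formulation in the variables $(r,v,t)$ and integrate in $v$ last. In polar coordinates $(|r|,t)=R(\sin\psi,\cos\psi)$, the domain is $0\le\psi<\psi_0=\frac\pi2\pm\theta$. A positive solution that vanishes on the boundary is therefore $G=R^\gamma f(\psi)$. Here $f>0$ is the minimizer in
\[
\lambda_\delta=\min_{f(\psi_0)=0}\frac{\int_0^{\psi_0}f'(\psi)^2\sin^{\delta-1}\psi\,d\psi}{\int_0^{\psi_0}f(\psi)^2\sin^{\delta-1}\psi\,d\psi},
\]
and $\gamma>1-\delta$ solves $\gamma(\gamma+\delta-1)=\lambda_\delta$. The energy of $G$ is locally finite because $2\gamma-2+\delta>-1$.

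We let $\delta\to0$. Put $I_\delta=\int_0^{\psi_0}\sin^{1-\delta}\psi\,d\psi$. Then
\[
I_\delta\to1-\cos\psi_0=1\pm\kappa,\qquad\int_0^{\psi_0}\sin^{\delta-1}\psi\,d\psi=\frac1\delta+O(1).
\]
By the Cauchy--Schwarz inequality, $\sup f^2\le I_\delta\int_0^{\psi_0}f'^2\sin^{\delta-1}\psi\,d\psi$. Hence $\lambda_\delta\ge(1+o(1))\,\delta/I_\delta$. The test function $\int_\psi^{\psi_0}\sin^{1-\delta}\psi'\,d\psi'$ gives the matching upper bound. It follows that $\gamma\to1$ and
\[
\alpha:=\frac{\gamma+\delta-1}{\delta}=\frac{\lambda_\delta}{\gamma\delta}\longrightarrow\frac1{1\pm\kappa}.
\]

Fix $\delta$ so small that $\alpha$ is within $\eps$ of this limit. The Riesz measure $\omega$ of $G$ is absolutely continuous by \eqref{eq:main}. On $\{\rho>0\}$, its density with respect to the area of $g$ is a constant multiple of $\rho^{\gamma-1}$. The sets $E_j=\Phi^{-1}(\{|r|<1/j,\ |v|<1\})$ therefore satisfy $|E_j|\approx j^{-\delta}$ and $\omega(E_j)\approx j^{-(\gamma+\delta-1)}$.
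\end{proof}

\subsection{The Laplacian}

We now prove the strict inequality in Theorem~\ref{thm:lap}. Put $s_0=\pi/(2\theta)>1$ and suppose, for a contradiction, that $p_2(\theta)\le1+2\theta/\pi$. This means that
\begin{equation}\label{hyp}
\text{harmonic measure above every $M$-Lipschitz graph is in $RH_{1+s}$ for $0<s<s_0$.}
\end{equation}

For $\xi\in\R^2$ with $|\xi|<M$, let $\cG(\xi)$ be the set of smooth $\varphi$ such that $\max|\nabla\varphi|<M$ and $\varphi(x)-\xi\cdot x$ is periodic with respect to some lattice. Let $G_\varphi$ be the positive harmonic function above the graph of $\varphi$ that vanishes on it, normalized by $|\nabla G_\varphi|\to1$ as $t\to\infty$. Its Riesz measure is $d\omega_\varphi=|\nabla G_\varphi|\,d\sigma_\varphi$, where $\sigma_\varphi$ is surface measure. By the divergence theorem, a period cell $Q$ has mass
\begin{equation}\label{flux}
\omega_\varphi(Q)=|Q|\sqrt{1+|\xi|^2}.
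\end{equation}
We write $\langle\,\cdot\,\rangle_\varphi$ for the $\omega_\varphi$-average over a period cell, and we define
\[
B_s(\xi)=\sup_{\varphi\in\cG(\xi)}\big\langle|\nabla G_\varphi|^s\big\rangle_\varphi\ \ge1.
\]
When the periodic part of $\varphi$ is fixed, the average depends continuously on $\xi$, by Schauder estimates. Hence $B_s$ is lower semicontinuous.

\begin{lemma}\label{lem:bell}
Assume \eqref{hyp} and let $0<s<s_0$. Then $B_s$ is bounded, and
\begin{equation}\label{dp}
\big\langle|\nabla G_\varphi|^s\,B_s(\nabla\varphi)\big\rangle_\varphi\le B_s(\xi)\qquad\text{for all }\varphi\in\cG(\xi).
\end{equation}
\end{lemma}

\begin{proof}
If $B_s$ were unbounded, there would be admissible $\varphi_j$ with $\langle|\nabla G_{\varphi_j}|^s\rangle_{\varphi_j}\to\infty$. After dilations and vertical translations, their period cells have diameter at most $1/10$, and $\varphi_j(x_j)=0$ at $x_j=(16j,0)$. The function equal to $\varphi_j$ on $\Delta(x_j,4)$ for each $j$ is $M$-Lipschitz, and it extends to $\R^2$ with the same constant. By Lemma~\ref{lem:cfms} and \eqref{flux}, harmonic measure above its graph violates $RH_{1+s}$ on the balls $\Delta(x_j,1)$. This contradicts \eqref{hyp}.

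To prove \eqref{dp}, fix $\varphi$, a period cell $Q$, and a continuous periodic function $H$ with $0<H<B_s(\nabla\varphi)$. By compactness, there are finitely many disjoint open sets $D_i\subset Q$ that cover almost all of $Q$, and smooth periodic functions $\phi_i$, with the following property. For $x\in D_i$, the function
\[
\varphi_{i,x}(x')=\nabla\varphi(x)\cdot x'+\phi_i(x')
\]
belongs to $\cG(\nabla\varphi(x))$ and satisfies $\langle|\nabla G_{\varphi_{i,x}}|^s\rangle_{\varphi_{i,x}}>H(x)$.

Choose compact sets $K_i\subset D_i$ that are finite unions of squares. Choose $\eta_i\in C_c^\infty(D_i)$ with $0\le\eta_i\le1$ and $\eta_i=1$ near $K_i$. Put
\[
\varphi_\eps(x)=\varphi(x)+\eps\sum_i\eta_i(x)\,\phi_i(x/\eps),\qquad x\in Q,
\]
and extend $\varphi_\eps-\varphi$ periodically. Up to $O(\eps)$, the gradient of $\varphi_\eps$ is a convex combination of $\nabla\varphi(x)$ and $\nabla\varphi(x)+\nabla\phi_i(x/\eps)$. So $\varphi_\eps\in\cG(\xi)$ for small $\eps$. By the maximum principle $G_{\varphi_\eps}\to G_\varphi$ uniformly, where both are extended by zero. Hence $\omega_{\varphi_\eps}\to\omega_\varphi$ weakly.

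Consider period cells $S$ of $\phi_i(\cdot/\eps)$ that lie in $K_i$ and shrink to a point $x$. Magnified by the factor $1/\eps$ about $S$, the graph of $\varphi_\eps$ converges smoothly on compact sets to that of $\varphi_{i,x}$. We normalize the magnified functions $G_{\varphi_\eps}$ at an interior point. By the Harnack, Carleson and Schauder estimates, they subconverge locally in $C^1$, up to the boundary. Every limit is a positive harmonic function vanishing on the limit graph, so it is a multiple of $G_{\varphi_{i,x}}$. By \eqref{flux}, the ratio of $|\nabla G_{\varphi_\eps}|$ on $S$ to the corresponding values of $|\nabla G_{\varphi_{i,x}}|$ is $(1+o(1))\,k_S$, where
\[
k_S=\omega_{\varphi_\eps}(S)/\sigma_\varphi(S).
\]
Consequently, uniformly over all such cells,
\[
\int_S|\nabla G_{\varphi_\eps}|^s\,d\omega_{\varphi_\eps}\ge(1-o(1))\int_SH\,k_S^{1+s}\,d\sigma_\varphi.
\]

On $\bigcup K_i$, the step functions with values $k_S$ converge weakly to $|\nabla G_\varphi|$. Sum over $S$, and use the convexity of $k\mapsto k^{1+s}$ together with \eqref{flux}. This gives
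\[
\omega_\varphi(Q)\,B_s(\xi)\ge\int_{\bigcup K_i}H\,|\nabla G_\varphi|^{1+s}\,d\sigma_\varphi.
\]
Now let $K_i$ exhaust $D_i$, and let $H$ increase to the lower semicontinuous function $B_s(\nabla\varphi)$.
\end{proof}

Testing \eqref{dp} with planar domains determines $B_s$ from below as $s\to s_0$. The result is an inequality that no longer involves $B_s$.

\begin{lemma}\label{lem:F}
Assume \eqref{hyp}. Then every $\varphi\in\cG(0)$ satisfies
\begin{equation}\label{Fineq}
\Big\langle\operatorname{Re}\big(\partial_tG_\varphi+i\,|\nabla_xG_\varphi|\big)^{s_0}\Big\rangle_\varphi\le1.
\end{equation}
\end{lemma}

\begin{proof}
Fix $0<s<s_0$ and a unit vector $\xi_0\in\R^2$. Put $V(\psi)=B_s(\xi_0\tan\psi)$ for $|\psi|<\theta$. For $r>0$ with $|\psi|+r<\theta$, define $\Phi$ in the upper half-plane by
\[
\log\Phi'(\zeta)=i\psi+re^{i\zeta}.
\]
Then $|\arg\Phi'|\le|\psi|+r$ and $\Phi(\zeta+2\pi)=\Phi(\zeta)+2\pi e^{i\psi}$. So $\Phi$ maps conformally onto the region above a smooth graph. As a function of $x\cdot\xi_0$, this graph belongs to $\cG(\xi_0\tan\psi)$, and $G=\operatorname{Im}\Phi^{-1}$.

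In terms of real $\zeta$, harmonic measure is $d\zeta$, the slope angle is $\psi+r\sin\zeta$, and $|\nabla G|=e^{-r\cos\zeta}$. Thus \eqref{dp} reads
\[
\frac1{2\pi}\int_0^{2\pi}e^{-sr\cos\zeta}\,V(\psi+r\sin\zeta)\,d\zeta\le V(\psi).
\]
The lower semicontinuous function $(\rho,\psi)\mapsto e^{-s\rho}V(\psi)$ is therefore superharmonic. Hence $V''+s^2V\le0$, and in particular $V$ is concave and continuous. Since $V>0$ and $s\theta<\pi$, the maximum principle on $[0,\theta)$ gives
\[
B_s(\xi_0\tan\psi)\ge B_s(0)\,\frac{\sin s(\theta-\psi)}{\sin s\theta},\qquad0\le\psi<\theta.
\]

Insert this in \eqref{dp} with $\xi=0$, divide by $B_s(0)<\infty$, and let $s\uparrow s_0$. As $s_0\theta=\pi/2$, we obtain
\[
\big\langle|\nabla G_\varphi|^{s_0}\cos\big(s_0\arctan|\nabla\varphi|\big)\big\rangle_\varphi\le1.
\]
This is \eqref{Fineq}, because $\nabla G_\varphi$ is normal to the graph.
\end{proof}

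\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:lap}]
It remains to violate \eqref{Fineq}. Let $\xi_1,\xi_2,\xi_3\in\R^2$ be unit vectors with sum zero, and put $g(x)=\sum_j\cos(\xi_j\cdot x)$. This function is periodic and has Laplacian $-g$. Its means over a period cell are
\[
\mean g^2=\mean|\nabla g|^2=\mean g^3=\tfrac32,\qquad\mean g|\nabla g|^2=\tfrac12\mean g^3=\tfrac34.
\]

For small $\eps>0$, the harmonic function $G=t+\eps g(x)e^{-t}$ equals $G_\varphi$ for some $\varphi\in\cG(0)$ with
\[
\varphi=-\eps ge^{-\varphi}=-\eps g(1+\eps g)+O(\eps^3).
\]
On the graph put $u=\partial_tG-1$ and $v=|\nabla_xG|^2$. Then
\[
u=\varphi,\qquad v=\eps^2|\nabla g|^2(1+2\eps g)+O(\eps^4),\qquad d\omega_\varphi=\big(1-\eps g+O(\eps^2)\big)\,dx.
\]
By Taylor's formula,
\[
\operatorname{Re}\big(1+u+i\sqrt v\big)^{s_0}=1+s_0u+\binom{s_0}2(u^2-v)+\binom{s_0}3(u^3-3uv)+O(\eps^4).
\]

We average each term. First, $\langle u\rangle_\varphi=0$, because $\partial_tG-1$ is a bounded periodic harmonic function that tends to $0$ at infinity. Next, $u^2-v=\eps^2(g^2-|\nabla g|^2)(1+2\eps g)+O(\eps^4)$. Hence, up to errors $O(\eps^4)$,
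\begin{align*}
\langle u^2-v\rangle_\varphi&=\eps^3\mean\big(g^3-g|\nabla g|^2\big)=\tfrac34\eps^3,\\
\langle u^3-3uv\rangle_\varphi&=-\eps^3\mean\big(g^3-3g|\nabla g|^2\big)=\tfrac34\eps^3.
\end{align*}
The left side of \eqref{Fineq} therefore equals
\[
1+\frac{(s_0-1)\,s_0\,(s_0+1)}{8}\,\eps^3+O(\eps^4).
\]
Since $s_0>1$, this exceeds $1$ for small $\eps>0$. So \eqref{hyp} is false.
\end{proof}

\section{Further remarks}

\subsection{The exact exponent for the Laplacian}
The extremal examples for Theorem~\ref{thm:main} have variable coefficients, and they need $n\ge2$. For the Laplacian, Theorem~\ref{thm:lap} leaves a gap of less than $0.22$ between the two bounds. The sequence $p_n(\theta)$ is nondecreasing in $n$. We do not know whether its limit is $1+\sin\theta$.

\subsection{Other coefficients}
Symmetry cannot be dropped. The elliptic measure of a real non-symmetric $t$-independent operator is in $A_\infty$ by \cite{HKMP}. However, the examples in \cite{KKPT} have symmetric part equal to the identity and require arbitrarily large $p$.

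We used $t$-independence twice: in the Rellich identity, and to write $u_z$ as the $t$-derivative of a solution. Corollary~\ref{cor:carl} does not cover the Dahlberg--Kenig--Pipher coefficients of \cite{DPP,BES}. It would be interesting to know whether the range $p>1+\kappa$ survives above an arbitrary Lipschitz graph when their Carleson norm vanishes at small scales.

\end{document}
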